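\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}[section]
\numberwithin{equation}{section}

\def\KK{\mathbb{K}}
\def\KP{\mathbb{KP}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\ii{\mathbf{i}}
\def\op{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Stable Hypersurfaces in Projective Spaces]{Stable Hypersurfaces in Complex and Quaternionic Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the volume-preserving stable hypersurfaces of $\mathbb{CP}^n$ with mean curvature $|H|\le H_0<2$, and those of $\mathbb{HP}^n$ with $|H|\le H_0<2\sqrt3$, when $n$ is large in terms of $H_0$. They all bound tubes around projective subspaces. In particular, every isoperimetric region with mean curvature in this range has the shape conjectured by Berger. No symmetry, topology or pinching is assumed.
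\end{abstract}
\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\KK$ be $\mathbb C$ or $\mathbb H$, of real dimension $d$, and give $\KP^n$ the quotient metric of the unit sphere in $\KK^{n+1}$. A \emph{tube} is a region congruent to
$$\{[x]:|x_1|^2+\dots+|x_k|^2\le\rho|x|^2\},\qquad 1\le k\le n,\quad 0<\rho<1 .$$
Geodesic balls are tubes, and so is the closed complement of any tube. A two-sided hypersurface with shape operator $A$ and constant mean curvature $H=\tr A$ is \emph{stable} if the second variation of area is nonnegative for all variations that preserve volume.

Chambers \cite{Ch} proved that centered balls are isoperimetric for a radial log-convex density, where log-convexity is exactly the condition that these balls be stable. His theorem is an instance of a basic question of the subject: in a space with a large symmetry group, must the minimizers be the stable hypersurfaces that the symmetry provides? The main test cases are the symmetric spaces of rank one. Silini \cite{Si} brought Chambers' method to bear on the noncompact ones, and these were recently settled by Kalaj \cite{Ka}. In the compact ones, $n$ families of candidates compete.

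\begin{conj}[Berger \cite{Be}; see also \cite{BZ,Ro}]\label{conj}
The isoperimetric regions of $\KP^n$ are tubes.
\end{conj}

We prove the following classification.

\begin{thm}[Stable Hypersurfaces Bound Tubes]\label{thm:main}
Let $0<H_0<2\sqrt{d-1}$. There is an $n_0$ such that, for $n\ge n_0$, the image of every closed, immersed, stable hypersurface of $\KP^n$ with $|H|\le H_0$ is the boundary of a tube.
\end{thm}

Each of the $n$ families has stable members in this range. The proof tolerates the singularities of isoperimetric boundaries, and so we also obtain the next theorem.

\begin{thm}[Isoperimetric Regions]\label{thm:iso}
Let $H_0$ and $n\ge n_0$ be as above.
\begin{enumerate}
\item An isoperimetric region of $\KP^n$ whose boundary has $|H|\le H_0$ is a tube, up to a set of measure $0$.
\item If one tube with $|H|\le H_0$ is isoperimetric, then Conjecture \ref{conj} holds at every volume strictly between the volume of that tube and the volume of its complement.
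\end{enumerate}
\end{thm}

These results fall short of Conjecture \ref{conj}. The dimension is large, the mean curvature is restricted, and we do not determine the volumes at which minimizers satisfy the restriction. To indicate its size, a Laplace expansion of the perimeters of tubes (which we neither prove nor use) suggests that the best tube of a given volume has $|H|<2\sqrt{d-1}$ when $0.15<k/n<0.85$ for $\mathbb C$, and when $0.07<k/n<0.93$ for $\mathbb H$.

Our approach is to lift the hypersurface to the sphere and to study a vector valued \emph{defect} $V$ which vanishes on tubes. Summing the stability inequality over all coordinates shows that $V$ is controlled by a set of \emph{soft} coordinates. Testing stability one soft coordinate at a time shows that they carry a negligible part of $V$. Hence $V=0$.

Stability in this sense, and the stability of tubes, were studied by Barbosa, do Carmo and Eschenburg \cite{BCE}. The closest earlier work concerns $\mathbb{RP}^n$. Do Carmo, Ritor\'e and Ros \cite{CRR} classified its two-sided minimal hypersurfaces of index one. From them we take test functions quadratic in the position and the normal, and the device of balancing these with the mixed product. Al\'ias, Brasil and Perdomo \cite{ABP} treated constant $|A|$. Viana \cite{Vi} published the classification of all stable hypersurfaces of $\mathbb{RP}^n$, and emphasized the equation $A^2=1+\beta A$ which also ends our proof. His theorem makes a tube isoperimetric in $\KP^n$ whenever its lift is the best real tube, which is the kind of input that Theorem \ref{thm:iso}(2) needs. We do not rely on it, as we could not verify one step of the arXiv version (the case $\beta_0=0$ of Lemma 4.2). The identity for $|A|^2$ below is a form of Yano's formula \cite{Ya}, and the role of the commutator of $A$ with the complex structure goes back to Okumura \cite{Ok}.

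%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of Proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Put $\delta=d-1$ and $m=d(n+1)-2$. Vectors are columns, scalars act on the right, and $\tr$ is the real part of the trace. For scalars, vectors and matrices we write $\langle F,F'\rangle=\tr F^*F'$ and $|F|^2=\langle F,F\rangle$. The operator norm is $|F|_\op$.

Take a closed stable hypersurface, or the regular part of an isoperimetric boundary \cite{Mo}, and let $\Sigma^m$ be its lift to $S^{m+1}\subset\KK^{n+1}$. Let $x$ be the position, $N$ the unit normal, and now $A=dN$. The lift has the same mean curvature, and we orient it so that $H\ge0$. We normalize the area of $\Sigma$ to be $1$. Integrals, means $\bar f=\int f$, variances and $L^2$ norms $\|f\|$ refer to this measure. Set
$$w=|A|^2-m .$$
Stability says that
$$Q(f)=\int|df|^2-(2m+w)|f|^2\ge0$$
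for every vector valued $f$ of mean zero which is \emph{invariant} under the unit scalars. In particular, invariant real functions satisfy
\begin{equation}\label{eq:poincare}
m\Var f\le\|\nabla f\|^2 .
\end{equation}

Singularities cause no trouble. By \cite[Lemma 3.1]{MR} there are compactly supported cutoffs $0\le\phi_j\le1$ with $\phi_j\to1$ and $\|\nabla\phi_j\|\to0$. Testing with $\phi_j$ minus a multiple of a fixed bump function gives $|A|\in L^2$. Stability then extends to bounded functions with gradient in $L^2$, and $\int\dv W=0$ whenever $W\in L^2$ and $\dv W\in L^1$. This covers every test function and every integration by parts below. Locally constant test functions show that $\Sigma$ is connected.

Let $\ii_1,\dots,\ii_\delta$ be the imaginary units. The fields $x\ii_s$ and $\xi_s=N\ii_s$ are tangent to $\Sigma$, and $A(x\ii_s)=\xi_s$. Define
$$\cD f=-\frac1\delta\sum_s(\xi_sf)\,\ii_s ,$$
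so that $\cD x=N$. The vector $G=\cD N$ satisfies $\langle G,x\rangle=1$, so we can write
$$G=x+\alpha N-U,\qquad\text{with $U$ tangent to $\Sigma$}.$$
Let $\beta=\bar\alpha$. The \emph{defect} of $\Sigma$ is
$$V=x+\beta N-G=U-(\alpha-\beta)N .$$
We shall use the matrices
$$\bar X=\int xx^*,\quad\bar Y=\int NN^*,\quad\bar S=\int xN^*,\quad M=\int Vx^*,$$
and, for Hermitian $B$, the invariant functions $X_B=\langle Bx,x\rangle$, $Y_B=\langle BN,N\rangle$ and $S_B=\langle Bx,N\rangle$. Note that $\tr\bar S=\tr M=0$. The next two propositions are proved in the Appendix.

\begin{prop}[Basic Identities]\label{prop:id}
We have $\int(\cD f)g^*=\int f(\cD g)^*$. The matrices $\bar S$ and $M$ are Hermitian, and
\begin{gather}
M=\bar X+\beta\bar S-\bar Y,\label{eq:M}\\
\tfrac12\Delta X_B=d\tr B-(m+1)X_B-Y_B-HS_B,\label{eq:lap}\\
(m+1)\bar X+\bar Y+H\bar S=d\,I,\label{eq:mink}\\
w=H\alpha+\Psi-\dv U,\qquad\text{where }\Psi\ge|U|^2.\label{eq:yano}
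\end{gather}
In particular, $\bar w-H\beta=\bar\Psi\ge0$.
\end{prop}

Call $f$ \emph{equivariant} if $f(x\lambda)=f(x)\lambda$ for unit scalars $\lambda$, and put $Q_0(f)=\int|df|^2-|A|^2|f|^2$.

\begin{prop}[Test Inequalities]\label{prop:test}
The matrix $\bar S$ is invertible, and the following hold.
\begin{enumerate}
\item If $f$ is equivariant and $\int xf^*=0$, then $Q_0(f)\ge2\delta\|f\|^2$.
\item For every matrix $\Gamma$ with $n+1$ columns,
$$2\delta\|\Gamma N\|^2\le H\tr(\Gamma\bar S\Gamma^*)+(2m-\bar w)|\Gamma\bar S|^2-2H\langle\Gamma(\bar X-\bar Y),\Gamma\bar S\rangle .$$
\item If $p,q$ are invariant Lipschitz functions of $x$ and $F=\int pxx^*+qNN^*$, then
\begin{multline*}
H\tr(F\bar S^{-1}F)+2\delta\|px+\cD(qN)-F\bar S^{-1}N\|^2\\
\le\int|\nabla p|^2+|\nabla q|^2+2\sum_s(\xi_sq)^2-w(p^2-q^2).
\end{multline*}
\item For a vector $a$, let $z=a^*x$, $\nu=a^*N$, $t=|z|^2$ and $f=t-\bar t$. Then
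$$\int H\alpha f^2+4f\langle a^*U,z\rangle\le2\int f\big(t+|\nu|^2+H\langle z,\nu\rangle\big).$$
\end{enumerate}
\end{prop}

We mostly use (3) with $p=u+1$ and $q=u-1$. Write
\begin{gather*}
M_u=M+\int u(xx^*+NN^*),\qquad\cT_u=H\tr(M_u\bar S^{-1}M_u),\\
R_u=V+ux+\cD(uN)-M_u\bar S^{-1}N .
\end{gather*}
Then $F=M_u-\beta\bar S$ and $\tr M_u=2\bar u$, so (3) becomes
\begin{equation}\label{eq:T}
\cT_u+2\delta\|R_u\|^2\le\int2|\nabla u|^2+2\sum_s(\xi_su)^2-4u(w-H\beta).
\end{equation}

The equality case, also proved in the Appendix, is the following.

\begin{lem}[Rigidity]\label{lem:rigid}
If $V\equiv0$, then $\Sigma$ projects into the boundary of a tube.
\end{lem}

It remains to show that $V\equiv0$ for large $n$. Suppose that there is a sequence of hypersurfaces as above with
\begin{equation}\label{eq:seq}
n\to\infty,\qquad0\le H\le H_0,\qquad V\not\equiv0 .
\end{equation}
The symbol $o(\cdot)$ refers to this sequence, $n$ is always large, and $c,C$ are positive constants which depend only on $H_0$.

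The matrix $\bar X$ is positive definite, since $\Sigma$ lies in no $\KK$-hyperplane. Choose a basis $a_0,\dots,a_n$ with
$$a_i^*\bar Xa_j=\delta_{ij},\qquad a_i^*\bar Sa_j=\theta_i\delta_{ij}.$$
The $\theta_i$ are real and nonzero. On a tube they are the principal curvatures of the lift. Put
$$\mu_i=2+H/\theta_i .$$
Given a constant $\Lambda_0\ge1$, we call the index $i$ \emph{soft} if $-\Lambda_0H\le\theta_i<0$.

\begin{lem}[First Defect Lemma]\label{lem:first}
For a suitable $\Lambda_0$ depending only on $H_0$, every sequence \eqref{eq:seq} satisfies:
\begin{enumerate}
\item $\|V\|\le Cm^{1/4}$ and $\bar\Psi\le Cm^{1/4}\|V\|$.
\item $\|V\|^2\le C\sum_{i\ \mathrm{soft}}|Ma_i|^2$.
\item If $\beta^2=o(m)$, then $\|\alpha-\beta\|=o(\|V\|)$ and $\sum_i\mu_i|Ma_i|^2\le o(\|V\|^2)$.
\end{enumerate}
\end{lem}

\begin{lem}[Second Defect Lemma]\label{lem:second}
Along a subsequence, $\sum_{i\ \mathrm{soft}}|Ma_i|^2=o(\|V\|^2)$.
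\end{lem}

Only the second lemma uses the bound $H_0<2\sqrt\delta$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:iso}]
Lemmas \ref{lem:first}(2) and \ref{lem:second} contradict each other, so no sequence \eqref{eq:seq} exists. Thus $V\equiv0$ for $n\ge n_0$, and Lemma \ref{lem:rigid} applies. The boundary of a tube is connected, so a closed hypersurface immersed in it covers it. A set of finite perimeter whose essential boundary lies in it is, up to a null set, one of its two sides. This proves Theorem \ref{thm:main} and Theorem \ref{thm:iso}(1).

The isoperimetric profile of $\KP^n$ is symmetric, and it is concave because the Ricci curvature is positive. The mean curvature of any minimizer is a supergradient of it (see \cite{Ri}). If one minimizer has $|H|\le H_0$, the same therefore holds for all minimizers of volume strictly closer to one half of the total. This gives Theorem \ref{thm:iso}(2).
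\end{proof}

The next two sections prove the two Defect Lemmas.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of First Defect Lemma}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Preliminary Lemmas and Definitions}

Since $\bar Y+H\bar S\ge-\frac{H^2}4\bar X$, equation \eqref{eq:mink} gives the upper bound in
\begin{equation}\label{eq:X}
\frac1{2m}\le\bar X\le\frac{d+o(1)}m .
\end{equation}
Hence $|\bar S|_\op\le Cm^{-1/2}$, and \eqref{eq:mink} with $\bar Y\le I$ gives the lower bound. It follows that $|\int Wx^*|\le Cm^{-1/2}\|W\|$ for every vector valued $W$. In particular $m|M|^2\le C\|V\|^2$.

Put $b_i=\bar Xa_i$ and
$$z_i=a_i^*x,\quad t_i=|z_i|^2,\quad\nu_i=a_i^*N=\theta_i(z_i+\zeta_i),\quad\eta_i=\|\zeta_i\|^2 .$$
The $z_i$ are orthonormal and $\int x\zeta_i^*=0$. Moreover
$$\bar X^{-1}=\sum a_ia_i^*,\qquad\bar S^{-1}=\sum\theta_i^{-1}a_ia_i^* .$$
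Thus $|a_i|^2\asymp m$, $|b_i|^2\asymp1/m$, and $\sum|Fa_i|^2\asymp m|F|^2$ for every matrix $F$.

For $t=|a^*x|^2$ with $|a|^2\le2m$, equation \eqref{eq:lap} gives
\begin{equation}\label{eq:t}
\Delta t\le Cm-mt,\qquad|\nabla t|^2\le Cmt .
\end{equation}
Multiplying by $t^j$ and integrating, we get $\int t^{j+1}\le C(j+1)\int t^j$. So each moment of $t$ is bounded independently of $n$. Diagonalizing a Hermitian $B$, we obtain $\||Bx|^2\|\le C|B|^2/m$, and therefore
\begin{equation}\label{eq:tail}
\int_E|Bx|^2\le C|E|^{1/2}|B|^2/m\qquad\text{for every }E\subset\Sigma .
\end{equation}

We use Bessel's inequality in the following form. If $\|\sum c_if_i\|^2\le K\sum|c_i|^2$ for all scalars $c_i$, then $\sum_i|\int Wf_i^*|^2\le K\|W\|^2$. We then say that the family $f_i$ has \emph{Bessel bound} $K$.

\begin{lem}\label{lem:prelim}
\begin{enumerate}
\item If $\theta_i<0$, then $H/|\theta_i|\le C$ and $\eta_i\le C$. If $\theta_i>0$, then $\|\nu_i\|^2\le2H\theta_i+C\theta_i^2$.
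\item The family of $\nu_i$ with $i$ soft has Bessel bound $CH^2$.
\item We have $-C\sqrt m\le\bar w\le C$. If $|u|\le1$, and $F$ is $\int uxx^*$ or $\int uNN^*$, then
$$\sum_i\frac H{|\theta_i|}|Fa_i|^2\le C\sqrt m .$$
\end{enumerate}
\end{lem}

\begin{proof}
Take $\Gamma=a^*$ in Proposition \ref{prop:test}(2). Since $\bar w\ge-m$ and $|\bar Ya|\le\|a^*N\|$,
\begin{equation}\label{eq:crude}
\|a^*N\|^2\le Ha^*\bar Sa+Cm|\bar Sa|^2+2H|\bar Xa||\bar Sa| .
\end{equation}
For $a=a_i$ this reads $\theta_i^2(1+\eta_i)\le H\theta_i+C\theta_i^2+CH|\theta_i|/m$, which gives (1). Combinations of the soft $a_i$ give (2).

Proposition \ref{prop:test}(3) with $(p,q)=(1,0)$ gives $\sum(H/\theta_i)|b_i|^2\le-\bar w$. By (1), the negative terms add up to at least $-C$. Hence
\begin{equation}\label{eq:bsum}
\sum_i\frac H{|\theta_i|}|b_i|^2\le C-\bar w .
\end{equation}
In particular $\bar w\le C$ and $H/|\theta_i|\le Cm^2$.

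Now let $a=\sum a_ic_i\sqrt{H/|\theta_i|}$, where the sum is over $|\theta_i|\le\sqrt m$ and $\sum|c_i|^2=1$. Then $a^*\bar Sa\le H$, $|\bar Sa|^2\le Cm^{-1/2}$ and $|\bar Xa|^2\le Cm$. By \eqref{eq:crude}, the corresponding functions $\nu_i\sqrt{H/|\theta_i|}$ have Bessel bound $C\sqrt m$. For $F=\int uNN^*$ we have $Fa_i=\int uN\nu_i^*$, so these indices contribute at most $C\sqrt m$ to the sum in (3). The others contribute at most $Cm^{-1/2}\cdot m|F|^2\le C\sqrt m$.

The choice $(p,q)=(0,1)$ now gives $\bar w\ge\sum(H/\theta_i)|\bar Ya_i|^2\ge-C\sqrt m$. For $F=\int uxx^*$ we have $|Fa_i|\le C|b_i|$, and \eqref{eq:bsum} finishes the proof.
\end{proof}

\begin{lem}\label{lem:var}
Let $v_0=\min\{\frac12,|\bar Y|_\op\}$. For Hermitian $B$ with $|B|=1$,
$$2m\Var S_B\le v_0+\sqrt{2dv_0}+o(1).$$
\end{lem}

\begin{proof}
Let $v=\int|BN|^2-\bar Y_B^2$. This is the variance of a probability distribution on the eigenvalues of $B$, which lie in an interval of length at most $\sqrt2$. So $v\le v_0$. Put $\sigma^2=\Var Y_B\le v$, $\tau^2=\Var((m+1)X_B)$ and $\gamma=\Cov((m+1)X_B,Y_B)$.

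Since $\|S_B\|^2\le C/m$ and $\bar w\ge-C\sqrt m$, Lemma \ref{lem:S} in the Appendix gives
$$2m\Var S_B\le2v-\sigma^2+\gamma+o(1).$$
We have $\|\nabla X_B\|^2\le4(d+o(1))/m$, so $\tau\le C$ by \eqref{eq:poincare}. Multiplying \eqref{eq:lap} by $X_B-\bar X_B$ and integrating, we get $\tau^2+\gamma\le2d+o(1)$. As $\gamma\le\sigma\tau$, it follows that $\gamma\le\sigma\sqrt{2d}+o(1)$. Finally, $\sigma\sqrt{2d}-\sigma^2$ is increasing for $0\le\sigma\le1/\sqrt2$.
\end{proof}

Let $\cU$ be the Hermitian part of $\int Ux^*$. It is traceless, and $m|\cU|^2\le C\|V\|^2$. Since $\langle M-\cU,B\rangle=-\Cov(\alpha,S_B)$, Lemma \ref{lem:var} gives
\begin{equation}\label{eq:MU}
2m|M-\cU|^2\le\big(v_0+\sqrt{2dv_0}+o(1)\big)\|V\|^2 .
\end{equation}

\subsection{Testing with a Variable Weight}

Write $\cT=\cT_0=\sum(H/\theta_i)|Ma_i|^2$. With $u=0$, inequality \eqref{eq:T} says that $2\delta\|R_0\|^2\le-\cT$. So the positive terms of $\cT$ are dominated by the negative ones, and by Lemma \ref{lem:prelim}(1),
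\begin{equation}\label{eq:abs}
\sum_i\frac H{|\theta_i|}|Ma_i|^2\le C\|V\|^2 .
\end{equation}
Take the constant $u=m^{-1/4}\|V\|$ in \eqref{eq:T}. By \eqref{eq:abs} and Lemma \ref{lem:prelim}(3), $4u\bar\Psi\le-\cT_u\le C\|V\|^2$. This is the bound on $\bar\Psi$ in Lemma \ref{lem:first}(1).

Next let $\lambda\in\{\frac12,1\}$, let $L\to\infty$ with $L\le m^{1/8}$, and put
$$B=\lambda\frac md\,\cU,\qquad u_0=\frac{L\|V\|}{\sqrt m},\qquad u=\max\big\{0,\min\{2u_0,\ u_0+\tfrac12X_B\}\big\}.$$
As $B$ is traceless, \eqref{eq:mink} gives $|\bar X_B|\le C|B|/m$. With \eqref{eq:poincare} we get $\|X_B\|\le C|B|/m\le C\|V\|/\sqrt m$. The truncation thus acts on a set of measure at most $C/L^2$, and by \eqref{eq:tail},
$$\|\nabla u-(Bx)^\top\|=o(\|V\|).$$
Since $u\ge0$, equation \eqref{eq:yano} gives
$$\int u(w-H\beta)\ge\int\langle U,\nabla u\rangle-Cu_0\|V\|=\langle\cU,B\rangle-o(\|V\|^2).$$
By Lemma \ref{lem:prelim}(3),
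\begin{equation}\label{eq:pert}
\sum_i\frac H{|\theta_i|}|(M_u-M)a_i|^2\le Cu_0^2\sqrt m=o(\|V\|^2),
\end{equation}
so $\cT_u=\cT+o(\|V\|^2)$. Therefore \eqref{eq:T} and \eqref{eq:X} yield
\begin{equation}\label{eq:gain}
\cT+2\delta\|R_u\|^2\le(2\lambda^2-4\lambda)\frac md|\cU|^2+2\sum_s\|\xi_su\|^2+o(\|V\|^2).
\end{equation}

We also apply Proposition \ref{prop:test}(2) with $\Gamma=F\bar S^{-1}$, where $F$ is $M$ or $M_u$, assuming that $m|F|^2\le C\|V\|^2$. By \eqref{eq:abs}, \eqref{eq:pert} and Lemma \ref{lem:prelim}(3), its last term is at most
$$2|F|\sum_i\frac H{|\theta_i|}|Fa_i|\,|(\bar X-\bar Y)a_i|\le Cm^{-1/4}\|V\|^2 .$$
Hence
\begin{equation}\label{eq:B}
2\delta\|F\bar S^{-1}N\|^2\le\cT+2m|F|^2+o(\|V\|^2).
\end{equation}

\subsection{Proof of First Defect Lemma}

Take $\lambda=\frac12$ in \eqref{eq:gain} and use $\sum(\xi_su)^2\le|\nabla u|^2$. This gives $\frac md|\cU|^2\le|\cT|+o(\|V\|^2)$. By \eqref{eq:B} with $F=M$, and then \eqref{eq:MU},
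\begin{align*}
\|V\|&\le\|R_0\|+\|M\bar S^{-1}N\|\le|\cT|^{1/2}+\sqrt{m/\delta}\,|M|+o(\|V\|)\\
&\le C|\cT|^{1/2}+\Big(\frac{1/2+\sqrt d}{2\delta}\Big)^{1/2}\|V\|+o(\|V\|).
\end{align*}
For $d=2$ and $d=4$ we have $\frac12+\sqrt d<2\delta$. Thus $\|V\|^2\le C|\cT|$.

By \eqref{eq:M} and $\tr\bar S=\tr M=0$, we also have $\cT=\sum(H/\theta_i)|(\bar X-\bar Y)a_i|^2$. So $|\cT|\le C\sqrt m$, which completes (1). Furthermore,
$$|\cT|\le\sum_{\theta_i<0}\frac H{|\theta_i|}|Ma_i|^2\le C\sum_{i\ \mathrm{soft}}|Ma_i|^2+\frac C{\Lambda_0}\|V\|^2,$$
with constants independent of $\Lambda_0$. Fixing $\Lambda_0$ large gives (2).

For (3), note that \eqref{eq:M} and $2\beta\bar S\le\beta^2\bar X+\bar Y$ imply
\begin{equation}\label{eq:Y}
\bar Y\le C(1+\beta^2)/m-2M .
\end{equation}
If $\beta^2=o(m)$, then (1) gives $|\bar Y|_\op=o(1)$ and $\|G\|\le1+|\beta|+\|V\|=o(\sqrt m)$. By \eqref{eq:mink}, $|\frac md\bar X-I|_\op=o(1)$, and by \eqref{eq:MU}, $\sqrt m|M-\cU|=o(\|V\|)$.

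Take $\lambda=1$, and let $L\to\infty$ so slowly that $L|\bar Y|_\op^{1/2}$ and $L\|G\|/\sqrt m$ tend to $0$. Then $|M_u-M|\le2u_0(|\bar X|+|\bar Y|)=o(\|V\|/\sqrt m)$. Direct differentiation gives $\sum_s\xi_s\xi_sX_B=2\delta(Y_B-\langle G,Bx\rangle)$. The $\xi_s$ are divergence free, so
$$\sum_s\|\xi_su\|^2=-\frac12\int u\sum_s\xi_s\xi_sX_B\le Cu_0\big(|\bar Y|_\op^{1/2}|B|+\|G\|\|Bx\|\big)=o(\|V\|^2).$$
In particular $\|ux+\cD(uN)\|=o(\|V\|)$, and \eqref{eq:gain} becomes
\begin{equation}\label{eq:sharp}
\cT+2\delta\|R_u\|^2\le-\frac{2m}d|M|^2+o(\|V\|^2).
\end{equation}
Since $\sum|Ma_i|^2=\frac md|M|^2+o(\|V\|^2)$, this proves the second claim of (3).

Now add \eqref{eq:sharp} to \eqref{eq:B} with $F=M_u$. We get
$$\|R_u\|^2+\|M_u\bar S^{-1}N\|^2\le\frac md|M|^2+o(\|V\|^2).$$
The decomposition $M_u\bar S^{-1}N=M_u\bar X^{-1}x+\sum M_ua_i\zeta_i$ is orthogonal, and the first summand already has squared norm $\frac md|M|^2+o(\|V\|^2)$. So the second summand and $R_u$ are both $o(\|V\|)$ in $L^2$. This means that $\|V-\frac mdMx\|=o(\|V\|)$. Pairing with $(\alpha-\beta)N$ and using Lemma \ref{lem:var} with $v_0=o(1)$, we conclude that
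$$\|\alpha-\beta\|^2=-\frac md\Cov(\alpha,S_M)+o(\|V\|^2)=o(\|V\|^2).$$
This completes the proof of Lemma \ref{lem:first}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Second Defect Lemma}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Inequalities for One Coordinate}

Put $U_i=a_i^*U$ and
\begin{gather*}
\upsilon_i=\int\langle U_i,z_i\rangle,\qquad e_i=1+\beta\theta_i-\theta_i^2,\\
g_i=\|(\alpha-\beta)z_i\|,\qquad r_i=\|U_i\|+g_i+\|(\alpha-\beta)\nu_i\| .
\end{gather*}
Then $\sum g_i^2\le Cm\|\alpha-\beta\|^2$ and $\sum r_i^2\le Cm\|V\|^2$, so that $r_i\le Cm^{3/4}$. Also $|Ma_i|\le Cr_i/\sqrt m$. The two expressions for $M$ give
\begin{equation}\label{eq:e}
a_i^*Ma_i=e_i-\theta_i^2\eta_i=\upsilon_i-\int(\alpha-\beta)\langle\nu_i,z_i\rangle .
\end{equation}
The last integral is at most $g_i\|\nu_i\|$ in absolute value. This is at most $C|\theta_i|g_i$ if $\theta_i<0$, and at most $CHg_i$ if $i$ is soft.

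A family of numbers $o_i$, defined on some set of indices, is \emph{negligible} if $\sum o_i^2=o(m\|V\|^2)$. For example, $o(1)r_i$ is negligible. We drop the index $i$ when it is fixed.

\begin{lem}\label{lem:one}
For every index,
\begin{equation}\label{eq:i}
\mu\upsilon+\int\Psi t+(2\delta+H\theta)\eta\le H\int(\alpha-\beta)\langle\zeta,z\rangle\le Hg\sqrt\eta .
\end{equation}
For soft indices, and with $f_L=\min\{t,L\}-1$ for $1\le L\le\infty$,
\begin{align}
\mu&\ge\eta-Cr/m,\label{eq:ii}\\
\theta^2\|z\zeta\|^2&\le C\eta+\text{a negligible family},\label{eq:iii}\\
(2+\mu)e&\le(1+\theta^2)\mu+C\Big[(1+|\beta\theta|)\sqrt\eta+\theta^2\|z\zeta\|^2+\frac rL\label{eq:iv}\\
&\hspace{7em}+H\|\alpha-\beta\|+H\int|\alpha-\beta||f_L||z||\zeta|\Big].\notag
\end{align}
\end{lem}

\begin{proof}
\emph{Proof of \eqref{eq:i}.} By \eqref{eq:gauss} in the Appendix, $Q_0(\nu,\cdot)=H\int\langle z,\cdot\rangle$ and $Q_0(z)=H\theta-\int wt$. Since $\zeta=\nu/\theta-z$, this gives $Q_0(\zeta)=H\theta-H/\theta-\int wt$. By \eqref{eq:yano}, $\int wt=2\upsilon+\int(H\alpha+\Psi)t$, and by \eqref{eq:e},
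$$\int\alpha t=\frac{\upsilon-1}\theta+\theta(1+\eta)-\int(\alpha-\beta)\langle\zeta,z\rangle .$$
Hence
\begin{equation}\label{eq:Q0}
Q_0(\zeta)=-\mu\upsilon-H\theta\eta-\int\Psi t+H\int(\alpha-\beta)\langle\zeta,z\rangle,
\end{equation}
and we apply Proposition \ref{prop:test}(1).

From now on the index is soft, so $|\theta|\asymp H$ and $|\mu|+\eta\le C$.

\emph{Proof of \eqref{eq:ii}.} Take $\Gamma=a^*$ in Proposition \ref{prop:test}(2). Use $\bar X-\bar Y=M-\beta\bar S$, $\bar w\ge H\beta$ and $|\langle Ma,b\rangle|\le Cr/m$, and divide by $\theta^2$:
$$2\delta(1+\eta)\le H/\theta+(2m+H\beta)|b|^2+Cr/m .$$
By \eqref{eq:M} and \eqref{eq:mink}, $(m+2+H\theta+\beta\theta)|b|^2=d+\langle Ma,b\rangle$. Substituting this, and then $\beta\theta=e-1+\theta^2$, we obtain
$$2\delta\eta\le\mu\big(1-(1+\theta^2)|b|^2\big)+(H/\theta-2)e|b|^2+Cr/m .$$
As $|e|\le C(r+\eta)$ and $|b|^2\le C/m$, inequality \eqref{eq:ii} follows.

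\emph{Proof of \eqref{eq:iii}.} Multiply the first inequality of \eqref{eq:t} by $|\zeta|^2$ and integrate by parts. This gives $\|z\zeta\|^2\le C\eta+C\|d\zeta\|^2/m$. By \eqref{eq:yano},
$$\|d\zeta\|^2\le Q_0(\zeta)+(m+H\beta)\eta+\int(H|\alpha-\beta|+3\Psi)|\zeta|^2+\tfrac12\|d\zeta\|^2 .$$
Here $H\beta\le\bar w\le C$, and $Q_0(\zeta)\le C(r+\eta)$ by \eqref{eq:Q0}. Therefore
$$\theta_i^2\|z_i\zeta_i\|^2\le C(\eta_i+r_i/m+h_i),\qquad h_i=\frac1m\int(|\alpha-\beta|+\Psi)|\theta_i\zeta_i|^2 .$$
Pointwise, $\sum_{\mathrm{soft}}|\nu_i-\theta_iz_i|^2\le Cm$. So $\sum h_i\le Cm^{1/4}\|V\|$ by Lemma \ref{lem:first}(1), and $h_i$ is negligible.

\emph{Proof of \eqref{eq:iv}.} Let $f=t-1$ and $\sigma^2=\Var t\le C$. Since $|\nu|\le|a|$, we have $\int t|\nu|^2\le C\sqrt m$. Thus
$$\|\nabla t\|^2=4\int\big(|a|^2t-t^2-\langle z,\nu\rangle^2\big)\ge cm,$$
while \eqref{eq:lap} gives $\|\nabla t\|^2=2(m+1)\sigma^2+O(\sqrt m)$. So $\sigma^2\ge c$.

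Let $\mathcal E$ denote the bracket in \eqref{eq:iv}. The right side of Proposition \ref{prop:test}(4) is at most $2(1+\theta^2+H\theta)\sigma^2+C\mathcal E$. On the left side, $H\int\alpha f^2\ge H\beta\sigma^2-C\mathcal E$, and replacing $f$ by $f_L$ in the other term costs at most $Cr/L$. Now $U_i=z+\alpha\nu-\cD\nu$, and the symmetry of $\cD$ gives
$$\int f_L\langle U_i,z\rangle=\int f_L\big(t+\alpha\langle\nu,z\rangle-|\nu|^2\big)+\frac1\delta\sum_s\int(\xi_sf_L)\langle\nu,z\ii_s\rangle .$$
Both $\frac12|\xi_st|$ and $|\langle\nu,z\ii_s\rangle|$ are at most $|\theta||z||\zeta|$. Inserting $\nu=\theta(z+\zeta)$, we see that this expression is at least $e\int f_Lt-C\mathcal E$, and hence at least $e\sigma^2-C\mathcal E$. Altogether,
$$0\le\big(2+2\theta^2+2H\theta-H\beta-4e\big)\sigma^2+C\mathcal E .$$
The quantity in parentheses equals $(1+\theta^2)\mu-(2+\mu)e$.
\end{proof}

Every index with $\mu_i<1$ is soft. So \eqref{eq:ii} shows that $\mu_i\ge-Cm^{-1/4}$ for all $i$.

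Define $c_0>0$ by $2c_0=2\delta-H_0\sqrt\delta$, and call an index \emph{admissible} if $2\delta+H\theta_i\ge c_0$. All indices with $\theta_i\ge-\sqrt\delta-c_0/H_0$ are admissible.

\begin{lem}\label{lem:positive}
Suppose that $H\|\alpha-\beta\|=o(\|V\|)$. On the admissible indices with $\upsilon_i>0$, the families $\upsilon_i$, $\sqrt{\eta_i}$ and $|\mu_i\upsilon_i|^{1/2}$ are negligible.
\end{lem}

\begin{proof}
The hypothesis makes $Hg_i$ and the constant family $H\|\alpha-\beta\|$ negligible. By \eqref{eq:i} and \eqref{eq:ii},
\begin{equation}\label{eq:muups}
-Cr^2/m\le\mu\upsilon\le CH^2g^2,
\end{equation}
which deals with the third family.

If $\mu\ge1$, then $\eta\le C\mu$ by Lemma \ref{lem:prelim}(1), and \eqref{eq:i} gives $\upsilon+\sqrt\eta\le CHg$.

If $\mu<1$, then \eqref{eq:i} and \eqref{eq:ii} give $(c_0+\upsilon)\eta\le Hg\sqrt\eta+Cr\upsilon/m$. As $\upsilon\le r\le Cm^{3/4}$, it follows that
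$$(1+\upsilon)\sqrt\eta\le CHg+Cm^{-1/8}r .$$
By \eqref{eq:e}, $|\beta\theta|\le C(1+\upsilon+Hg)$. So $(1+|\beta\theta|)\sqrt\eta$ and $e-\upsilon$ are negligible. The last term in \eqref{eq:iv} is at most $CLHg$, which is negligible if $L\to\infty$ slowly enough. With \eqref{eq:iii}, inequality \eqref{eq:iv} then gives $\upsilon_i\le C\mu_i^++o_i$ for a negligible family $o_i\ge0$. Multiplying by $\upsilon_i$ and using \eqref{eq:muups}, we get $\upsilon_i\le C(Hg_i+o_i)$.
\end{proof}

\subsection{Proof of Second Defect Lemma}

Let $\theta_-$ be the negative root of $1+\beta\theta-\theta^2$. Then $\beta=\theta_--1/\theta_-$ and
\begin{equation}\label{eq:factor}
e_i=(1-\theta_i/\theta_-)(1+\theta_i\theta_-).
\end{equation}
After passing to a subsequence, either $H\to0$ or $H\ge c$, and either $\beta^2=o(m)$ or $\beta^2\ge cm$. Constants may now depend on the subsequence. If $H\to0$ or $\beta^2=o(m)$, then by Lemma \ref{lem:first}(3),
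\begin{equation}\label{eq:small}
H\|\alpha-\beta\|=o(\|V\|).
\end{equation}
So we may assume that one of the following three cases holds throughout.

\begin{proof}[First Case: $H\ge c$ and $\beta^2\ge cm$]
Since $H\beta\le C$, we have $\beta\le-c\sqrt m$. We show that there is no soft index. For such an index $|\theta|\asymp1$ and $e\asymp|\beta|$. Also $|\zeta|\le C\sqrt m$ and $\|\zeta\|\le C$, so H\"older's inequality gives
$$\|(1+t)^2\zeta\|^2\le C\Big(\int|\zeta|^{8/3}\Big)^{3/4}\le Cm^{1/4}.$$
As $\|\alpha-\beta\|\le Cm^{1/4}$, equation \eqref{eq:e} gives $|e-\upsilon|\le Cm^{3/8}$, and the first inequality in \eqref{eq:i} gives $\mu\upsilon\le Cm^{3/8}$. Thus $\mu\le o(1)$, and by \eqref{eq:ii} both $\mu$ and $\eta$ are $o(1)$. Now \eqref{eq:iv} with $L=\infty$ gives $e\le o(|\beta|)+Cm^{3/8}$, which is impossible.
\end{proof}

\begin{proof}[Second Case: \eqref{eq:small} holds and $\theta_-\le-\sqrt\delta$]
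We first select a set $\mathcal S$ of soft indices. If $H\to0$, take all of them. Otherwise $\beta^2=o(m)$, and we take those with $\mu_i\le\varepsilon_n$, where $\varepsilon_n\to0$ slowly. By Lemma \ref{lem:first}(3) and the lower bound on the $\mu_i$, the remaining indices contribute $o(\|V\|^2)$ to $\sum|Ma_i|^2$.

In both situations, using \eqref{eq:ii} in the second, the indices of $\mathcal S$ satisfy $\theta_i^2\eta_i=o(1)$ and $|\theta_i|\le H_0/2+o(1)$. Since $H_0/2<\sqrt\delta$, they are admissible, and \eqref{eq:factor} gives $e_i\ge c(1+|\beta\theta_i|)$. On the other hand, $e_i\le\upsilon_i^++CHg_i+o(1)$ by \eqref{eq:e}. Lemma \ref{lem:positive} therefore shows that
\begin{equation}\label{eq:few}
\sum_{i\in\mathcal S}(1+\beta^2\theta_i^2)=o(m\|V\|^2).
\end{equation}
We have $Ma_i=(1+\beta\theta_i)b_i-\bar Ya_i$, and \eqref{eq:few} disposes of the first term.

For the second, let $v_l$ be orthonormal eigenvectors of $\bar Y$, with eigenvalues $\lambda_l$, and let $\tau=L(1+\beta^2)/m$ with $L\to\infty$ slowly. The eigenvalues $\lambda_l\le\tau$ contribute at most $\tau\|\nu_i\|^2\le C\tau\theta_i^2$ to $|\bar Ya_i|^2$. The sum of this over $\mathcal S$ is $o(\|V\|^2)$ by \eqref{eq:few}. If $\lambda_l>\tau$, then \eqref{eq:Y} gives $\lambda_l\le4|Mv_l|$. By Lemma \ref{lem:prelim}(2),
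$$\sum_{\lambda_l>\tau}\sum_{i\in\mathcal S}|v_l^*\bar Ya_i|^2\le C\sum_{\lambda_l>\tau}\lambda_l\le\frac{C|M|^2}\tau\le\frac CL\|V\|^2 .$$
Hence $\sum_{\mathcal S}|Ma_i|^2=o(\|V\|^2)$.
\end{proof}

\begin{proof}[Third Case: \eqref{eq:small} holds and $\theta_->-\sqrt\delta$]
Since $Ma_i=\int xU_i^*-\int(\alpha-\beta)x\nu_i^*$, Lemma \ref{lem:prelim}(2) and \eqref{eq:small} give
\begin{equation}\label{eq:target}
\sum_{i\ \mathrm{soft}}|Ma_i|^2\le Cm\Big|\int Ux^*\Big|^2+o(\|V\|^2).
\end{equation}
With Lemma \ref{lem:first}(2), this implies $\|V\|\le C\|U\|$. Also $\beta\ge-\sqrt\delta$, so $\|U\|^2\le\bar w-H\beta\le C$. Thus $\|V\|\le C$. We show in four steps that the right side of \eqref{eq:target} is $o(\|V\|^2)$. Put $\omega_i=|a_i|^{-2}\asymp1/m$ and $\mu_-=2+H/\theta_-\le2$.

\smallskip
\emph{Step 1. We have}
\begin{equation}\label{eq:L1}
\sum\omega_i|\upsilon_i|=o(\|V\|),\qquad\max\{\mu_-,0\}\sum\omega_i|\upsilon_i|=o(\|V\|^2).
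\end{equation}
We first prove this with $\upsilon_i^+$ in place of $|\upsilon_i|$. For an index that is not admissible, \eqref{eq:factor} and \eqref{eq:e} give $\upsilon\le-c\theta^2+C|\theta|g$, while $H|\theta|\ge c$. So
\begin{equation}\label{eq:nonadm}
\upsilon\le-c\qquad\text{or}\qquad Hg\ge c .
\end{equation}
In particular $\upsilon^+\le CrHg$, and these indices contribute $o(\|V\|^2)$ to $\sum\omega_i\upsilon_i^+$.

For admissible indices, the first claim follows from Lemma \ref{lem:positive} and the Cauchy--Schwarz inequality. For the second, note that $\mu_-\le\mu$ if $\theta>0$. If $\theta<0$, then by \eqref{eq:factor},
$$\mu-\mu_-=-\frac H{|\theta|}\cdot\frac e{1+\theta\theta_-}.$$
Using \eqref{eq:e}, Lemma \ref{lem:prelim}(1) and $H|\theta|\le2\delta$, we deduce that
\begin{equation}\label{eq:mu}
-C(|\upsilon|+Hg+\eta)\le\mu-\mu_-\le C(|\upsilon|+Hg).
\end{equation}
So if $\upsilon>0$, then $\mu_-\upsilon\le\mu\upsilon+C(\upsilon+Hg+\sqrt\eta)\upsilon$, and Lemma \ref{lem:positive} applies again.

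To pass to $|\upsilon_i|$, it suffices to show that $\sum\omega_i\upsilon_i=o(\|V\|^2)$. Since $x=\sum b_jz_j$ and $U=\sum b_iU_i$,
$$0=\int\langle U,x\rangle=\sum_{i,j}\mathrm{Re}\Big(b_i^*b_j\int z_jU_i^*\Big).$$
The matrix $(b_i^*b_j)$ is the inverse of $(a_i^*a_j)$. By \eqref{eq:M} and \eqref{eq:mink}, $d\,a_i^*a_j=-a_i^*Ma_j$ for $i\ne j$, so the off-diagonal part of $(a_i^*a_j)$ has norm at most $C\sqrt m\|V\|$. Both $(a_i^*a_j)$ and its diagonal part are at least $cmI$. Hence $|(b_i^*b_j)-\mathrm{diag}(\omega_i)|\le Cm^{-3/2}\|V\|$. By Bessel's inequality, the matrix $(\int z_jU_i^*)$ has norm at most $C\sqrt m\|V\|$. Thus $|\sum\omega_i\upsilon_i|\le C\|V\|^2/m$.

\smallskip
\emph{Step 2. Let $J$ be the set of admissible indices with $\theta_i<0$ and $\upsilon_i\ge-\|V\|$, and let $T=\sum_J\omega_it_i$. Then $\int|U|^2T=o(\|V\|^2)$.}

By \eqref{eq:i}, $\int|U|^2t_i\le CH^2g_i^2-\mu_i\upsilon_i$ for $i\in J$. The indices with $\upsilon_i>0$ are handled by Lemma \ref{lem:positive}. For the others, \eqref{eq:mu} gives
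$$-\mu_i\upsilon_i\le\big(\max\{\mu_-,0\}+C\|V\|\big)|\upsilon_i|+CHg_ir_i ,$$
and we sum using \eqref{eq:L1}.

\smallskip
\emph{Step 3. The set $J$ has at least $cn$ elements.}

By \eqref{eq:L1}, only $o(n)$ indices have $|\upsilon_i|\ge c\|V\|$. By \eqref{eq:nonadm}, only $o(n)$ indices are not admissible. So it is enough to show that the number $n_-$ of negative $\theta_i$ is at least $cn$.

Let $c_1>0$ be small. If $0<\theta_i\le c_1$, then $\|\nu_i\|^2\le Cc_1$ by Lemma \ref{lem:prelim}(1), and \eqref{eq:e} gives $\upsilon_i\ge\frac34-C\sqrt{c_1}\,g_i$. So $\upsilon_i\ge\frac14$ or $g_i^2\ge c/c_1$. As $\sum g_i^2\le Cn$, we can fix $c_1$ so that there are at most $n/4$ such indices. If $n_-\le n/2$, then at least $n/4$ indices have $\theta_i>c_1$. Now $\sum\theta_i|b_i|^2=\tr\bar S=0$ and $\sum\theta_i^2\le\sum\|\nu_i\|^2\le Cn$. Hence
$$cn\le\sum_{\theta_i<0}|\theta_i|\le C\sqrt{n\,n_-}.$$

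\smallskip
\emph{Step 4. Conclusion.} By Step 3, $\bar T\ge c$. We have $T=X_B$ with $B=\sum_J\omega_ia_ia_i^*$ and $|B|_\op\le C$. So $\Var T\le C/m$ by \eqref{eq:poincare}, and $E=\{T<\bar T/2\}$ has measure at most $C/m$. By Step 2, $\int_{\Sigma\setminus E}|U|^2=o(\|V\|^2)$. By \eqref{eq:tail} for rank one matrices, $|\int_Exx^*|_\op=o(1/m)$. Splitting $\int Ux^*$ into the integrals over $E$ and its complement, we obtain $m|\int Ux^*|^2=o(\|V\|^2)$.
\end{proof}

This completes the proof of Lemma \ref{lem:second}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix: Computations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Nothing in this section requires $n$ to be large. Since $H$ is constant,
\begin{equation}\label{eq:gauss}
\Delta x=-mx-HN,\qquad\Delta N=-|A|^2N-Hx .
\end{equation}
Comparing $\int(\Delta x)N^*$ with $\int x(\Delta N)^*$, we get
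\begin{equation}\label{eq:wS}
\int w\,xN^*=H(\bar Y-\bar X).
\end{equation}
Below, $\tau$ runs over an orthonormal basis of $T\Sigma$. We have $x^*N=0$ and
$$x^*\tau=\sum_s\ii_s\langle\tau,x\ii_s\rangle,\qquad N^*\tau=\sum_s\ii_s\langle\tau,\xi_s\rangle .$$
Put $G_s=-(A\xi_s)\ii_s$, so that $G$ is the average of the $G_s$. The symmetry of $A$ gives $\langle G_s,x\rangle=1$ and $\langle G,\xi_s\rangle=0$.

\begin{proof}[Proof of Proposition \ref{prop:id}]
Fix $s$, let $J$ be multiplication by $\ii_s$, and let $\xi=JN$. Then $\nabla_\tau\xi=(JA\tau)^\top$, so $\dv\xi=0$. This gives the symmetry of $\cD$. Hence $\int xN^*=\int Nx^*$ and $\int Gx^*=\bar Y$, which proves \eqref{eq:M}. Equation \eqref{eq:lap} follows from \eqref{eq:gauss} and $\sum\langle B\tau,\tau\rangle=d\tr B-X_B-Y_B$. Integrating it gives \eqref{eq:mink}.

For this proof only, write $G_s=x+\alpha_sN-U_s$ with $U_s$ tangent. Then $U_s=\nabla_\xi\xi$. Let $A'$ be the compression of $A$ to $\{x,Jx,N,JN\}^\perp$. We have
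\begin{gather*}
|A\xi|^2=1+\alpha_s^2+|U_s|^2,\qquad|A|^2=|A'|^2+2+\alpha_s^2+2|U_s|^2,\\
\tr(\nabla\xi\circ\nabla\xi)=\tr(JA'JA')=\tfrac12|JA'-A'J|^2-|A'|^2,
\end{gather*}
where traces and norms are those of real operators. The Gauss equation gives $\mathrm{Ric}(\xi,\xi)=m-1+H\alpha_s-|A\xi|^2$. As $\xi$ is divergence free, $\dv(\nabla_\xi\xi)=\mathrm{Ric}(\xi,\xi)+\tr(\nabla\xi\circ\nabla\xi)$. Therefore
\begin{equation}\label{eq:yanos}
w=H\alpha_s+|U_s|^2+\tfrac12|JA'-A'J|^2-\dv U_s .
\end{equation}
Averaging over $s$ gives \eqref{eq:yano}, where $\Psi$ is the average of the two middle terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:test}]
If $f$ is equivariant, then $xf^*$ is invariant, and the derivative of $f$ along $x\ii_s$ is $f\ii_s$. Expanding $|\tau f^*+x(\partial_\tau f)^*|^2$, we find $|d(xf^*)|^2=|df|^2+(m-2\delta)|f|^2$. Thus
\begin{equation}\label{eq:row}
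Q(xf^*)=Q_0(f)-2\delta\|f\|^2,
\end{equation}
which proves (1).

By \eqref{eq:gauss}, $Q_0(\Gamma N,\cdot)=H\int\langle\Gamma x,\cdot\rangle$. Inequality (2) is the expansion of $Q(x(\Gamma N)^*-\bar S\Gamma^*)\ge0$ by means of \eqref{eq:row} and \eqref{eq:wS}.

For (4), equation \eqref{eq:lap} with $B=aa^*$ gives
$$0\le Q(f)=2\int f\big(t+|\nu|^2+H\langle z,\nu\rangle\big)-\int wf^2 .$$
We then use \eqref{eq:yano} and $\langle U,\nabla t\rangle=2\langle a^*U,z\rangle$.

Suppose that $\bar Sa=0$ with $a\ne0$. By (2), $\nu\equiv0$, so $(m+1)\bar t=d|a|^2$ by \eqref{eq:mink}. Then \eqref{eq:gauss} forces $H=0$. Moreover $a^*U=z+\alpha\nu-\cD\nu=z$, so (4) reads $4\Var t\le2\Var t$. Thus $t$ is a constant strictly between $0$ and $|a|^2$. This contradicts $|\nabla t|^2=4t(|a|^2-t)$, so $\bar S$ is invertible.

For (3), we have $|d(NN^*)|^2=2|A|^2-2\sum|G_s|^2$. Hence
\begin{equation}\label{eq:QY}
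Q(qNN^*)=\int|\nabla q|^2+wq^2-2\delta q^2|G|^2-2q^2\sum_s|G_s-G|^2 .
\end{equation}
The matrices $xf^*$ and $NN^*$ are orthogonal. Pair $\tau f^*+x(\partial_\tau f)^*$ with $(\partial_\tau q)NN^*+q(A\tau)N^*+qN(A\tau)^*$ and sum over $\tau$. Four of the six products survive, and they give
$$\sum_s(\xi_sq)\langle\xi_s,f\rangle+Hq\langle N,f\rangle-\delta q\langle G,f\rangle-\delta q\langle N,\cD f\rangle .$$
Since $\cD(qN)=qG-\frac1\delta\sum(\xi_sq)\xi_s$ and $\cD$ is symmetric,
$$Q(xf^*,qNN^*)=\int Hq\langle N,f\rangle-2\delta\langle\cD(qN),f\rangle .$$
Also $|\cD(qN)|^2=q^2|G|^2+\delta^{-2}\sum(\xi_sq)^2$. Dropping the last term of \eqref{eq:QY}, we obtain
\begin{multline*}
Q(xf^*+qNN^*)\le Q_0(f)-2\delta\|f+\cD(qN)\|^2\\
+\int|\nabla q|^2+2\sum_s(\xi_sq)^2+wq^2+2Hq\langle N,f\rangle .
\end{multline*}
Take $f=px-F\bar S^{-1}N$. Then $xf^*+qNN^*$ has mean zero, and
$$Q_0(f)+2H\int q\langle N,f\rangle=\int\big(|\nabla p|^2-wp^2\big)-H\tr(F\bar S^{-1}F).$$
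This proves (3).
\end{proof}

\begin{lem}\label{lem:S}
For Hermitian $B$, write $X,Y,S$ for $X_B,Y_B,S_B$. Then
\begin{align*}
2m\Var S\le{}&2\int(|BN|^2-Y^2)+\Cov\big(Y,(m+1)X+Y+HS\big)\\
&+H\int S(X-Y)-2H\Big(\int S\Big)\int(X-Y)-\bar w\Big(\int S\Big)^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $\kappa=\sum\langle B\tau,A\tau\rangle$. By \eqref{eq:gauss}, $(\Delta+2m+w)S=2\kappa-H(X+Y)$. We have
$$\dv(BN)^\top=\kappa-mS-HY,\qquad\nabla S=(BN)^\top+A(Bx)^\top,$$
and $\langle\nabla X,\nabla Y\rangle=4\langle A(Bx)^\top,(BN)^\top\rangle$. Using $\int\dv(S(BN)^\top)=0$ to eliminate $\int S\kappa$, we get
$$Q(S)=\int HS(X-Y)-2mS^2+2|(BN)^\top|^2+\tfrac12\langle\nabla X,\nabla Y\rangle .$$
By \eqref{eq:lap}, the last term gives the covariance in the statement. Also $|(BN)^\top|^2\le|BN|^2-Y^2$. It remains to expand $Q(S-\int S)\ge0$ by means of \eqref{eq:wS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
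If $V\equiv0$, then $M=0$, and both sides of \eqref{eq:T} vanish for $u=0$. So the term dropped from \eqref{eq:QY} is zero, and $G_s=G=x+\beta N$ for every $s$. For small constant $u>0$, inequality \eqref{eq:T} gives $4u\bar\Psi\le O(u^2)$. Hence $\Psi\equiv0$.

Fix $J$ and $\xi$ as in the proof of Proposition \ref{prop:id}. We now know that $A(Jx)=\xi$ and $A\xi=Jx+\beta\xi$. By \eqref{eq:yanos}, $A$ commutes with $J$ on the orthogonal complement of these two vectors. For $\tau,\tau'$ in this complement, differentiating the formula for $A\xi$ gives
$$\langle(\nabla_\tau A)\xi,\tau'\rangle=\langle J(1+\beta A-A^2)\tau,\tau'\rangle .$$
The left side is symmetric by the Codazzi equation, and the right side is skew. So $A^2=1+\beta A$ on all of $T\Sigma$, and both roots occur on the span of $Jx$ and $\xi$.

A connected hypersurface of the sphere with exactly two principal curvatures, both constant, is an open part of a product of two round spheres lying in complementary orthogonal subspaces \cite[Theorem 3.29]{CR}. These subspaces are determined by $\Sigma$, so the connected group of unit scalars preserves each of them. They are therefore $\KK$-linear, and the product projects onto the boundary of a tube.
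\end{proof}

\end{document}
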